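\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rk}{\operatorname{R}}
\newcommand{\ark}{\widetilde{\operatorname{R}}}
\newcommand{\mm}[1]{\langle #1\rangle}
\newcommand{\Patrascu}{P\u{a}tra\c{s}cu}

\title{Polynomial Cell-Probe Lower Bounds for the\\ Multiphase Problem with Linear Preprocessing}
\author{Claude}
\date{Autonomous unpublished manuscript}

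\begin{document}
\maketitle

\begin{abstract}
We prove \Patrascu's Multiphase Conjecture for every cell-probe data structure whose preprocessing is a linear sketch of the input sets over $\F_2$. Updates and queries may be adaptive, nonlinear and randomized, with error $1/3$. For $n^{9/4}$ sets over $[n]$, both Disjointness and Inner Product require time $n^{1/32-o(1)}$ per operation. The bound carries over to reachability, subgraph connectivity and triangle detection. When the updates are linear as well, preprocessing may have any polynomial size: for $N$ sets over $[N]$, amortized update time $N^{1-\eps}$ forces query time $N^{\Omega(1)}$.

The proof is a reduction from matrix multiplication. A data structure with time $\tau$ must satisfy $\tau\ge n^{(\omega-2)(3-\omega)/6-o(1)}$, and we then apply the recent lower bound $\omega\ge9/4$. For nonlinear preprocessing the conjecture remains open.
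\end{abstract}

\section{Introduction}\label{sec:intro}

We prove polynomial cell-probe lower bounds for the multiphase problem that put no restriction on the update and query algorithms. Our one structural assumption is that the memory produced by preprocessing is a linear function of the input.

In the multiphase problem \cite{Pat10}, sets $S_1,\dots,S_m\subseteq[n]$ are preprocessed, the elements of a set $X$ are inserted, and a query $q$ asks whether $S_q$ and $X$ are disjoint. \Patrascu\ allotted time $mn\tau$, $n\tau$ and $\tau$ to the three phases. He conjectured that $\tau$ must be polynomial in $n$ when $m$ is a suitable power of $n$, and showed that this would give polynomial lower bounds for many dynamic problems. The best general lower bound is $\Omega((\log n/\log\log n)^2)$ \cite{Ko26b,Ko26c}.

Linear preprocessing may store the incidence matrix of the sets, any linear code or low-degree extension of it, tables of parities in the style of the Four Russians, and randomized graph sketches over $\F_2$ such as those introduced in \cite{AGM12}. We show that no such memory, even together with arbitrary updates and queries, can refute the conjecture. We do not prove the conjecture in full. Sorted lists, hash tables and integer counters are not linear over $\F_2$, and for preprocessing of that kind the bounds of \cite{Ko26b,Ko26c} remain the best known.

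\subsection{Previous work}\label{sec:previous}

\paragraph{Unrestricted data structures.}
Dynamic lower bounds rose from $\Omega(\log n/\log\log n)$ \cite{FS89} to $\Omega(\log n)$ \cite{PD06}, and then to $\Omega((\log n/\log\log n)^2)$ for queries with long answers \cite{Lar12}. For one-bit answers, Larsen, Weinstein and Yu \cite{LWY20} passed the logarithm, and Ko reached the squared bound for multiphase Inner Product \cite{Ko26a} and Disjointness \cite{Ko26b}. Our starting point is his extension to amortized updates and bounded error \cite{Ko26c}. The squared bound is now known to be tight for some Boolean problems \cite{Ko26d,RP26}, and a conditional natural-proofs barrier lies at the same scale \cite{KLMS26}. Meanwhile the 3SUM hypothesis, from which \Patrascu\ derived his conjecture, has been refuted \cite{AVW26}.

\paragraph{Polynomial bounds under restrictions.}
Polynomial bounds are known for non-adaptive data structures \cite{BL15}, for queries that must access the two parts of memory in a restricted order \cite{KW20,DL20}, and for the update time when queries are extremely fast \cite{CGL15}. All of these constrain the operations that follow preprocessing. For matrix-vector multiplication, Chakraborty, Kamma and Larsen \cite{CKL18} treat memories consisting of the raw matrix and a small index. Our memories may be redundant encodings, polynomially larger than the matrix.

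\paragraph{Linear data structures.}
If a data structure is linear in $X$, the preprocessed sets supply random coefficients, and a counting argument gives strong bounds. Linearity in the preprocessed sets is different. The coefficients then come from $X$ and $q$, the operations may depend on these in any way, and the counting argument does not apply. This resembles the setting of explicit static linear problems, where strong bounds imply matrix rigidity \cite{DGW19}. The polynomial group-model bounds of \cite{Lar14} require oblivious operations and bounded coefficients.

\paragraph{Matrix multiplication.}
We rely on one deep recent result, a polynomial lower bound on the rank of rectangular matrix multiplication \cite{Vas26} (Fact~\ref{fact:lower}). The idea of deriving other lower bounds from it is taken from \cite{WH26}, which finds a matrix product inside a linear circuit for a Kronecker power by differentiating in generic parameters. Our reduction is different. It groups products that have a common factor and applies Sch\"onhage's method for direct sums \cite{Sch81}; such groupings have been used to speed up multiplication algorithms, for example in \cite{KMW26}.

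\subsection{Our results}\label{sec:results}

Let $A\in\F_2^{m\times n}$ be the incidence matrix of the sets. Preprocessing is \emph{linear of size $s$} if, once the coins are fixed, every memory bit is an affine function of $A$ and at most $s$ cells depend on $A$. Write $T_u$ for the expected total number of probes made while inserting $X$, and $t_q$ for the expected number made by the query. All results allow error $1/3$ and have logarithmic word size. They hold both for Disjointness and for Inner Product, which asks for $|S_q\cap X|\bmod 2$.

\paragraph{The Multiphase Conjecture.}
Our main theorem has the parameters of the conjecture. Here $\omega$ is the exponent of matrix multiplication over $\F_2$.

\begin{theorem}[Linear preprocessing]\label{thm:main}
Fix $\gamma\ge9/4$ and let $m=\lceil n^\gamma\rceil$. If a data structure for the multiphase problem has linear preprocessing of size $mn\tau$, $T_u\le n\tau$ and $t_q\le\tau$, then
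\[
 \tau\ \ge\ n^{(\omega-2)(3-\omega)/6-o(1)}\ \ge\ n^{1/32-o(1)}.
\]
\end{theorem}

Only the second inequality uses \cite{Vas26}. For deterministic Disjointness a polynomial bound follows from a simple dimension count, because certifying disjointness requires many linear measurements. The theorem is of interest for randomized Disjointness, where two random parities suffice as a test, and for Inner Product.

\paragraph{Update--query trade-off.}
The query time stays polynomial if preprocessing is polynomially larger and the updates have almost enough time to write down all $m$ answers.

\begin{theorem}[Trade-off]\label{thm:tradeoff}
For every $C\ge1$ there are $K,\delta>0$ such that the following holds for $n^K\le m\le n^{O(1)}$ and large $n$. Every data structure with linear preprocessing of size $mn^C$ and $T_u\le m/n^K$ has $t_q\ge n^\delta$. For Inner Product this holds even if the update algorithm is given $A$ free of charge.
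\end{theorem}

The last sentence lets the memory contain $m/n^K$ further cells that are arbitrary functions of $A$ and $X$.

\paragraph{Unlimited preprocessing.}
Call a data structure \emph{linear} if its preprocessing is linear and, for fixed coins and insertions, the updates probe addresses independent of $A$ and write affine functions of $A$. The addresses and coefficients may depend arbitrarily on the insertions, and the query is still unrestricted. For these data structures we can work in the setting of \cite{Ko26c}, where preprocessing may fill the whole address space.

\begin{theorem}[Linear data structures]\label{thm:linear}
For all $C\ge1$ and $0<\eps<1$ there is $\delta>0$ such that the following holds for large $N$. Every linear data structure for $N$ sets over $[N]$, with word size at most $C\log N$ and amortized insertion time $t_u\le N^{1-\eps}$, has $t_q\ge N^\delta$.
\end{theorem}

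The threshold on $t_u$ is best possible. Maintaining one parity per set, or two random parities for Disjointness, is a linear data structure with $t_u=O(N)$ and $t_q=O(1)$.

\paragraph{Graph applications.}
Section~\ref{sec:applications} deduces polynomial bounds for incremental reachability, subgraph connectivity and triangle detection when the initial graph is stored as a linear sketch.

\subsection{Proof overview}\label{sec:overview}

\paragraph{Shared cells speed up multiplication.}
An algorithm that multiplies $d\times d$ matrices with $R\approx d^\omega$ products begins by computing $R$ linear forms in the $n=d^2$ entries of the first matrix. Run it on $M$ independent inputs, and view the $M$ first matrices as the rows of one array. Each of the $MR$ forms is the inner product of a row with a fixed set, so it is the answer to a multiphase query.

Suppose that each form is a sum of about $\tau$ stored cells, out of about $Mn\tau$ in total. After expanding the products, a typical cell is a factor in about $R/n$ of them. Products with a common factor form a scalar-vector product, and recursion handles these more cheaply than unrelated products. If $\omega>2$ then $R/n$ is polynomially large, and the saving would beat the exponent $\omega$ unless $\tau$ is polynomial too.

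\paragraph{Removing the updates.}
A real query also reads cells written by the updates, which need not be linear. These cells are determined by the few linear forms that the updates have read. We use only polynomially many sets $X$ and take $m$ larger still. All these forms can then be set to zero, at the price of half the rows.

\paragraph{From Disjointness to exact sums.}
A Disjointness query need not compute any prescribed sum. We show that it must compute, modulo what the updates read, the parity of its row on \emph{some} subset $Y\subseteq X$ of constant density. We would like to repeat with $X\setminus Y$. However, $Y$ depends on the row, and we cannot afford separate updates for each row. We therefore arrange the rows in a grid with $O(\log n)$ dimensions and use one dimension per repetition. Along a line in the current direction all rows have the same remaining set, so they can share one update phase. The grid has quasi-polynomially many rows, which is harmless because the number of rows cancels from the final inequality.

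\paragraph{Organization.}
Section~\ref{sec:prelim} collects the facts about tensors and fixes the model. Section~\ref{sec:proof} carries out the reduction and proves the three theorems. Section~\ref{sec:applications} treats graph problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.}
All linear algebra is over $\F_2$, and a \emph{form} is a linear form. For a matrix $A$ with $n$ columns, a row $q$ and a set $Y\subseteq[n]$, put $\phi_{q,Y}(A)=\sum_{j\in Y}A_{qj}$. The matrix with a single one in position $(q,j)$ is $e_{qj}$. For a space $W$ of forms, $W^\perp$ is their common zero set.

\subsection{Tensor rank}\label{sec:tensors}

We follow \cite{BCS97}. A tensor is a trilinear form in three groups of variables. We write $T\le T'$ if $T$ arises from $T'$ by a linear substitution in each group. This relation is preserved by tensor products and by permuting the groups. The direct sum of $M$ copies of $T$ is $M\odot T$. The rank $\rk(T)$ is the least number of products of three forms, one from each group, that sum to $T$. The asymptotic rank is $\ark(T)=\lim_j\rk(T^{\otimes j})^{1/j}$. Both are monotone under $\le$.

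The matrix multiplication tensor is $\mm{a,b,c}=\sum_{i\le a,\,j\le b,\,l\le c}x_{ij}y_{jl}z_{li}$. Its three parameters multiply under tensor products, and permuting them preserves its rank. For an integer $k\ge1$, the exponent $\omega_k$ satisfies
\[
 \rk(\mm{d,d,d^k})=d^{\omega_k+o(1)}\quad(d\to\infty),\qquad
 \ark(\mm{d,d,d^k})=d^{\omega_k}\quad(d\ge1),
\]
and $\omega=\omega_1$. We also use the trivial bounds $d^{k+1}\le\rk(\mm{d,d,d^k})\le d^{k+2}$.

\begin{fact}[Direct sums \cite{Sch81}]\label{fact:sum}
$\ark(M\odot T)=M\ark(T)$ for every tensor $T\ne0$.
\end{fact}
\begin{proof}
The inequality $\le$ is immediate. If $\rk(P\odot T)\le QP$ for integers $P,Q$, then $P\odot T^{\otimes j}\le Q\odot(P\odot T^{\otimes(j-1)})$. By induction $\rk(T^{\otimes j})\le Q^jP$, so $\ark(T)\le Q$. Apply this to $T^{\otimes i}$ with $P=M^i$. Since $\rk(P\odot T^{\otimes i})\ge P$, we get $\ark(T)^i\le2\rk((M\odot T)^{\otimes i})/M^i$. Take $i$-th roots and let $i\to\infty$.
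\end{proof}

\begin{fact}[Upper bounds \cite{CW90,LR83}]\label{fact:upper}
Over every field, $\omega<2.376$, and $\omega_k-k\to1$ as $k\to\infty$.
\end{fact}

We use the next result, \cite[Corollary~2 and Section~4.1]{Vas26}, in the form stated in \cite{WH26}.

\begin{fact}[Lower bound \cite{Vas26}]\label{fact:lower}
Over every field and for all integers $d,k\ge1$, the rank of $\mm{d,d^k,d}$ is at least $d^{1+k+1/(4k)}$. Hence $\omega_k\ge k+1+1/(4k)$, and in particular $\omega\ge9/4$.
\end{fact}

The numbers $\omega_k-k-1$ are thus positive and tend to zero. Their successive differences
\begin{equation}\label{eq:eta}
 \eta_k:=\omega_k+1-\omega_{k+1}
\end{equation}
are therefore positive for infinitely many $k$. Also $\eta_k\le1$.

\subsection{Cell-probe model}\label{sec:model}

Cells have $w=\Theta(\log n)$ bits, and there are at most $2^w$ of them. Only reads and writes of cells are charged. All phases have free access to a common random tape $\theta$, which can only help the data structure.

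\paragraph{The multiphase problem.}
Phase~I receives an arbitrary $A\in\F_2^{m\times n}$ and prepares the memory. Phase~II inserts the elements of $X\subseteq[n]$ in increasing order. Phase~III receives $q\in[m]$ and outputs one bit. Phases~II and~III may be told all of $X$ for free. As the query comes last, we may assume that it does not write.

\paragraph{Time and error.}
On every fixed $(A,X,q)$, the output is wrong with probability at most $1/3$, Phase~II makes at most $T_u$ probes in expectation, and Phase~III makes at most $t_q$. We may assume $T_u,t_q\ge1$. Amortized insertion time $t_u$ gives $T_u\le nt_u$.

Stop Phase~II after $100T_u$ probes and Phase~III after $100t_q$ probes, with a default output. By Markov's inequality the error is then below $0.36$. From now on we consider only this truncated data structure. It has finitely many possible behaviours as $\theta$ varies, so all the expectations below are finite sums.

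\subsection{Batched tables}\label{sec:tables}

The following object links data structures to tensors. A \emph{$(\sigma,\kappa)$-table} for sets $X_1,\dots,X_R\subseteq[n]$ consists of an integer $M\ge1$, a list of at most $\sigma M$ forms on $\F_2^{M\times n}$, and sublists $I(p,\rho)$ such that
\[
 \phi_{p,X_\rho}=\sum_{\ell\in I(p,\rho)}\ell\quad(p\in[M],\ \rho\in[R]),
 \qquad\sum_{p,\rho}|I(p,\rho)|\le\kappa MR.
\]
So $\sigma$ is the space per row and $\kappa$ is the average query time. The number $M$ of rows is unrestricted.

\section{Main proof}\label{sec:proof}

The proof has four steps. Step~1 extracts partial sums from a data structure. Step~2 assembles them into a batched table for any given family of sets. Step~3 inserts the table into a matrix multiplication algorithm, and Step~4 compares the result with the exponent.

\subsection{The three settings}\label{sec:settings}

Fix a data structure with linear preprocessing of size $s$. Let $\cL_\theta$ be the set of nonzero linear parts of the memory bits after Phase~I, so that $|\cL_\theta|\le sw$. Put $t=\lceil100wt_q\rceil$. We define two further parameters $r$ and $u$ according to the kind of update algorithm.
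\begin{description}
\item[General updates.] Phase~II is arbitrary. Put $r=\lceil100wT_u\rceil$ and $u=0$.
\item[Linear updates.] The data structure is linear. Put $r=0$ and $u=\lceil100wT_u\rceil$. Truncation preserves linearity, since the probed addresses do not depend on $A$.
\item[Informed updates.] The problem is Inner Product, and Phase~II is given $A$. Its writes can be encoded in $b=O(wT_u)$ bits. Put $r=2500\,b\,(t+1)$ and $u=0$.
\end{description}

\subsection{Step 1: partial sums}\label{sec:step1}

\begin{theorem}[Simulation theorem]\label{thm:simulation}
Suppose $r\le m/40$. For every tape $\theta$ and every $X\subseteq[n]$ there are a space $W(\theta,X)$ of forms of dimension at most $r$, a set $\cH(\theta,X)$ of at most $u$ forms, and sets $Y_q=Y_q(\theta,X)\subseteq X$ for $q\in[m]$, with these properties.
\begin{enumerate}[label=(\alph*)]
\item Modulo $W(\theta,X)$, each $\phi_{q,Y_q}$ is a sum of at most $t$ forms from $\cL_\theta\cup\cH(\theta,X)$.
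\item For every $X$ and uniform $q\in[m]$, we have $\E_{\theta,q}|Y_q(\theta,X)|\ge|X|/8$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof for general and linear updates]
Fix $X$ and, for the moment, $\theta$.

\emph{Executions are affine subspaces.}
With general updates, Phase~II learns about $A$ only through the values of at most $r$ forms from $\cL_\theta$. The inputs that produce a given execution make up an affine subspace $\Lambda$, which we call an \emph{update leaf}. The space $W(\Lambda)$ of forms that are constant on $\Lambda$ is spanned by the forms read. Everything written in Phase~II is determined by $\Lambda$. We set $\cH=\emptyset$. With linear updates, we use a single update leaf $\Lambda=\F_2^{m\times n}$, so $W(\Lambda)=0$, and we let $\cH$ consist of the linear parts of the bits written.

In both settings, query $q$ divides each $\Lambda$ into affine \emph{query leaves} $\Lambda'$. The output is constant on $\Lambda'$. The space $W(\Lambda')$ of forms constant on $\Lambda'$ is spanned by $W(\Lambda)$ and at most $t$ forms from $\cL_\theta\cup\cH$.

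\emph{A query involves many entries of its row.}
Let $E_q$ be the span of the forms $A_{qj}$ with $j\in X$. Then $Z_q=E_q^\perp$ is the set of inputs with $S_q\cap X=\emptyset$. Let $\mu$ be uniform on all inputs, $\mu_q$ uniform on $Z_q$, and $\mu_{q,j}$ uniform on $Z_q+e_{qj}$ for $j\in X$. In both problems the correct answer is constant under $\mu_q$ and takes the opposite value under $\mu_{q,j}$.

For a leaf $\Lambda'$ of query $q$, let $J(\Lambda')\subseteq X$ be the set of $j$ for which $A_{qj}$ occurs in some form of $W(\Lambda')\cap E_q$. If $j\in X\setminus J(\Lambda')$, then
\[
 e_{qj}\in(W(\Lambda')\cap E_q)^\perp=W(\Lambda')^\perp+Z_q.
\]
So some translation preserves $\Lambda'$ and carries $Z_q$ to $Z_q+e_{qj}$. It follows that $\mu_q(\Lambda')=\mu_{q,j}(\Lambda')$, and the output on $\Lambda'$ is wrong under one of these two distributions. Summing over such leaves and averaging over $\theta$ gives $\Pr_{\theta,\,A\sim\mu_q}[j\notin J(\Lambda')]\le2\cdot0.36$. Therefore
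\begin{equation}\label{eq:many}
 \E_{\theta,\,A\sim\mu_q}|J(\Lambda')|\ge0.28\,|X|.
\end{equation}

\emph{One update leaf serves many rows.}
Say that an update leaf $\Lambda$ \emph{sees} $q$ if $W(\Lambda)\cap E_q\ne0$. The spaces $E_q$ are independent, so $\Lambda$ sees at most $r$ rows. If $\Lambda$ does not see $q$, then $W(\Lambda)^\perp+Z_q$ is the whole input space. In that case $\Lambda$ meets all cosets of $Z_q$ equally, and $\mu_q(\Lambda)=\mu(\Lambda)$. Taking complements, the event that $q$ is seen also has the same probability under $\mu_q$ and $\mu$.

Let $g_q(\Lambda)$ be the maximum of $|J(\Lambda')|$ over the leaves $\Lambda'\subseteq\Lambda$ of query $q$. For each $\theta$,
\[
 \E_{A\sim\mu_q}|J(\Lambda')|\le\E_{A\sim\mu}\,g_q(\Lambda)+|X|\Pr_{A\sim\mu}[\Lambda\text{ sees }q].
\]
Average over $\theta$ and $q$, and use \eqref{eq:many}:
\[
 \E_\theta\ \E_{A\sim\mu}\ \E_q\ g_q(\Lambda)\ge(0.28-r/m)\,|X|\ge|X|/4.
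\]
For each $\theta$, choose the leaf $\Lambda$ that maximizes $\E_q g_q(\Lambda)$, and put $W(\theta,X)=W(\Lambda)$. For each $q$, choose $\Lambda'\subseteq\Lambda$ attaining $g_q(\Lambda)$. A uniform element of $W(\Lambda')\cap E_q$ involves each $j\in J(\Lambda')$ with probability $1/2$. So this space contains a form $\phi_{q,Y_q}$ with $|Y_q|\ge g_q(\Lambda)/2$, which gives (b). Property (a) holds because this form lies in $W(\Lambda')$.
\end{proof}

For informed updates we remove the advice by running many queries, a standard device in lower bounds with preprocessing; see, for example, \cite{CGLQ20}.

\begin{proof}[Proof for informed updates]
Fix $X$ and $\theta$, and let $U(A)\in\{0,1\}^b$ encode the writes of Phase~II. Any string $z\in\{0,1\}^b$ can be read as a list of writes. With $z$ fixed, a query learns about $A$ only through at most $t$ forms from $\cL_\theta$.

Put $h=2500b$. Draw a uniform $A$ and independent uniform rows $q_1,\dots,q_h$. For each $z$, run these queries in order with the writes $z$, and after each one reveal its correct answer $\phi_{q_i,X}(A)$. Let $W_i^z$ be the span of all forms read or revealed in the first $i$ rounds. Call round $i$ \emph{fresh} if $\phi_{q_i,X}$ lies outside the span of $W_{i-1}^z$ and the forms read by query $i$.

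For fixed $z$, the output of a fresh round is correct with probability exactly $1/2$, given everything observed so far. Let $D_z$ be the number of correct fresh rounds minus the number of wrong fresh rounds. This is a sum of $h$ martingale differences in $[-1,1]$, so $\E e^{\lambda D_z}\le e^{\lambda^2h/2}$ for all $\lambda$. By the usual maximal inequality,
\[
 \E\max_zD_z\le\sqrt{2hb\ln2}\le0.03h.
\]
Now take $z=U(A)$. The number of fresh rounds is at most $\max_zD_z$ plus twice the number of wrong rounds. Averaged also over $\theta$, it is at most $(0.03+0.72)h=3h/4$.

For each $\theta$, choose $i$, $A$ and $q_1,\dots,q_{i-1}$ to maximize the probability over $q_i$ that round $i$ is not fresh for $z=U(A)$. Put $W(\theta,X)=W_{i-1}^{U(A)}$, which has dimension at most $h(t+1)=r$, and put $\cH=\emptyset$. Let $Y_q=X$ if the choice $q_i=q$ makes the round not fresh, and $Y_q=\emptyset$ otherwise. Then (a) holds and $\E_{\theta,q}|Y_q|\ge|X|/4$.
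\end{proof}

\subsection{Step 2: a batched table}\label{sec:step2}

\begin{lemma}[Exact sums]\label{lem:table}
Let $L=\lceil8\ln n\rceil$ and suppose that $40LRr\le m$. Then every family $X_1,\dots,X_R\subseteq[n]$ has a $(\sigma,\kappa)$-table with
\[
 \sigma=2n+\frac{2L(sw+Ru)}{m},\qquad\kappa=2Lt+2.
\]
\end{lemma}
\begin{proof}
Consider matrices with $n$ columns and $M_0=m^L$ rows, indexed by $p=(p_1,\dots,p_L)\in[m]^L$. A \emph{line in direction $l$} is a set of $m$ rows that agree in all coordinates except $p_l$. Ordered by $p_l$, these rows make up an $m\times n$ matrix. So every form on $\F_2^{m\times n}$ has a copy on each line. There are $M_0/m$ lines in each direction.

\emph{Peeling.}
Draw independent tapes $\theta_1,\dots,\theta_L$. For each $p$ and $\rho$, define
\[
 X^0_{p,\rho}=X_\rho,\qquad
 Y^l_{p,\rho}=Y_{p_l}(\theta_l,X^{l-1}_{p,\rho}),\qquad
 X^l_{p,\rho}=X^{l-1}_{p,\rho}\setminus Y^l_{p,\rho}.
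\]
The set $X^{l-1}_{p,\rho}$ depends only on $\rho$, on $p_1,\dots,p_{l-1}$ and on $\theta_1,\dots,\theta_{l-1}$. In particular, \emph{it is the same for all rows of a line in direction $l$}. For uniform $p$, it is also independent of $(\theta_l,p_l)$. Hence Theorem~\ref{thm:simulation}(b) gives $\E|X^L_{p,\rho}|\le(7/8)^Ln\le1$. Fix tapes for which the average of $|X^L_{p,\rho}|$ over $p$ and $\rho$ is at most $1$.

\emph{The list.}
Start with the $M_0n$ entries of the matrix. For every direction $l$ and every line in that direction, add the copies on that line of $\cL_{\theta_l}$ and of the $R$ sets $\cH(\theta_l,X^{l-1}_{p,\rho})$. The list has at most
\[
 M_0n+L\,(M_0/m)(sw+Ru)=\sigma M_0/2
\]
forms. Let $W^*$ be the sum of the corresponding copies of the spaces $W(\theta_l,X^{l-1}_{p,\rho})$, over all directions, all lines and all $\rho$. Then $\dim W^*\le L(M_0/m)Rr\le M_0/2$.

The sets $Y^1_{p,\rho},\dots,Y^L_{p,\rho},X^L_{p,\rho}$ partition $X_\rho$. Apply Theorem~\ref{thm:simulation}(a) to the first $L$ of them, and use single entries for the last. Modulo $W^*$, this writes $\phi_{p,X_\rho}$ as a sum of at most $Lt+|X^L_{p,\rho}|$ forms from the list. These sums have at most $(Lt+1)M_0R=\kappa M_0R/2$ terms in total.

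\emph{Eliminating $W^*$.}
By Gaussian elimination there are $\dim W^*$ pivot entries such that the equations $W^*=0$ express the pivots as linear functions of the other entries. Keep the $M\ge M_0/2$ rows that contain no pivot. Extend any $M\times n$ matrix on these rows by setting the remaining non-pivot entries to zero and solving for the pivots. The extension is linear, and $W^*$ vanishes on its image. Composing the listed forms with it turns the congruences for the kept rows into identities. There are at most $\sigma M$ forms and at most $\kappa MR$ terms.
\end{proof}

\subsection{Step 3: a too-good multiplication algorithm}\label{sec:step3}

Let $d=\lfloor\sqrt n\rfloor$ and fix $k\ge1$. Take a decomposition
\[
 \mm{d,d,d^k}=\sum_{\rho=1}^Ra_\rho(x)\,b_\rho(y)\,c_\rho(z),
 \qquad R=\rk(\mm{d,d,d^k}).
\]
Identify the $d^2$ variables $x$ with the first $d^2$ elements of $[n]$, and let $X_\rho$ be the set of variables occurring in $a_\rho$. We call $X_1,\dots,X_R$ the \emph{hard family for $k$}.

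\begin{lemma}[Sharing factors]\label{lem:share}
Suppose that the hard family has a $(\sigma,\kappa)$-table with $M$ rows. For every integer $B\ge1$ there is an integer $H\le M(\sigma+\kappa R/B)$ with
\begin{equation}\label{eq:share}
 M\odot\mm{d,d,d^k}\ \le\ H\odot\mm{1,1,B}.
\end{equation}
\end{lemma}
\begin{proof}
Let $x^p,y^p,z^p$ be the variables of the $p$-th copy. Place $x^p$ in row $p$ of an $M\times n$ matrix $x$, padded with zeros. Then $a_\rho(x^p)=\phi_{p,X_\rho}(x)$, so
\[
 M\odot\mm{d,d,d^k}
 =\sum_{p,\rho}\phi_{p,X_\rho}(x)\,b_\rho(y^p)\,c_\rho(z^p)
 =\sum_\ell\ \ell(x)\sum_{(p,\rho):\ \ell\in I(p,\rho)}b_\rho(y^p)\,c_\rho(z^p).
\]
Split each inner sum into groups of $B$ terms and at most one smaller group. This produces at most $\sigma M+\kappa MR/B$ groups. Each group, multiplied by its factor $\ell(x)$, arises by substitution from $\mm{1,1,B}=x_0\sum_{i\le B}y_iz_i$.
\end{proof}

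\subsection{Step 4: comparing exponents}\label{sec:step4}

\begin{lemma}[Table lower bound]\label{lem:exponent}
If the hard family for $k$ has a $(\sigma,\kappa)$-table, then for every integer $B\ge1$,
\begin{equation}\label{eq:rect}
 d^{\omega_k}\le(\sigma+\kappa R/B)\,B^{1-\eta_k}.
\end{equation}
If $k=1$, then also
\begin{equation}\label{eq:square}
 d^{\omega}\le(\sigma+\kappa R/B)\,B^{\omega/3}.
\end{equation}
\end{lemma}
\begin{proof}
Tensor both sides of \eqref{eq:share} with $\mm{B,B,B^k}$:
\[
 M\odot\mm{dB,dB,(dB)^k}\le H\odot\mm{B,B,B^{k+1}}.
\]
Taking asymptotic ranks and using Fact~\ref{fact:sum} gives $M(dB)^{\omega_k}\le HB^{\omega_{k+1}}$. By \eqref{eq:eta} and the bound on $H$, this implies \eqref{eq:rect}.

For $k=1$, take the tensor product of \eqref{eq:share} with its two cyclic shifts:
\[
 M^3\odot\mm{d^3,d^3,d^3}\le H^3\odot\mm{B,B,B}.
\]
Thus $M^3d^{3\omega}\le H^3B^\omega$, and cube roots give \eqref{eq:square}.
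\end{proof}

\subsection{Completing the dynamic bounds}\label{sec:completing}

In each proof $L$ and $w$ are $n^{o(1)}$, so Lemma~\ref{lem:table} has $\kappa\le n^{o(1)}t_q$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $(\omega-2)(3-\omega)/6\le1/24$, we may assume $1\le\tau\le n^{1/24}$. Use general updates and the hard family for $k=1$, so that $R=n^{\omega/2+o(1)}$. By Fact~\ref{fact:upper},
\[
 40LRr\le n^{1.188+1+1/24+o(1)}\le n^{9/4}\le m
\]
for large $n$. Lemma~\ref{lem:table} gives a table with $\sigma\le n^{1+o(1)}\tau$ and $\kappa\le n^{o(1)}\tau$. Put $B=\lceil R/n\rceil=n^{\omega/2-1+o(1)}$. Then \eqref{eq:square} reads
\[
 n^{\omega/2}\le n^{1+o(1)}\,\tau\,n^{(\omega/2-1)\omega/3}.
\]
Hence $\tau\ge n^{(\omega/2-1)(1-\omega/3)-o(1)}$, which is the first inequality. The function $(\omega-2)(3-\omega)/6$ increases on $[2,5/2]$ and equals $1/32$ at $\omega=9/4$. Facts~\ref{fact:upper} and~\ref{fact:lower} now give the second.
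\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Choose $k\ge2C+2$ with $\eta_k>0$, and put $K=k/2+3$ and $\delta=\eta_k/2$. The hard family for $k$ has
\[
 n^{C+3/2-o(1)}\le R\le n^{k/2+1}.
\]
Suppose $t_q<n^\delta$, so in particular $t_q<n^{1/2}$. For both general and informed updates, $r\le n^{1/2+o(1)}m/n^K$, and therefore $40LRr\le m$. Lemma~\ref{lem:table} gives a table with $\sigma\le n^{C+o(1)}\le R/n$. With $B=n$, inequality \eqref{eq:rect} becomes $d^{\omega_k}\le(1+\kappa)Rn^{-\eta_k}$. Since $R=d^{\omega_k+o(1)}$, we get $\kappa\ge n^{\eta_k-o(1)}$. This contradicts $\kappa\le n^{\delta+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Put $m=N$ and $n=\lfloor N^{\eps/2}\rfloor$, and use only inputs whose sets lie in $[n]$. Then $T_u\le nN^{1-\eps}\le m/n$ and $s\le2^w\le n^{3C/\eps}$. Choose $k\ge6C/\eps+2$ with $\eta_k>0$. For large $n$, the hard family has $R\ge\max\{sn,n^3\}$.

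The updates are linear, so $r=0$ and $u\le n^{o(1)}m/n$. Lemma~\ref{lem:table} gives a table with
\[
 \sigma\le2n+n^{o(1)}(s+R/n)\le R/d.
\]
With $B=d$, inequality \eqref{eq:rect} becomes $d^{\omega_k}\le(1+\kappa)Rd^{-\eta_k}$. Hence $t_q\ge d^{\eta_k-o(1)}=N^{\eps\eta_k/4-o(1)}$, and $\delta=\eps\eta_k/5$ suffices.
\end{proof}

\section{Graph applications}\label{sec:applications}

We use the standard reductions from the multiphase problem \cite{Pat10}, in the form given in \cite{Ko26c}. The initial graph is preprocessed, and linearity refers to its edge-indicator vector over $\F_2$. Words have logarithmic size, and each query has error at most $1/3$. We consider three problems.
\begin{enumerate}[label=(\alph*)]
\item \emph{Incremental reachability.} Arcs are inserted, and a query asks whether a given vertex reaches a fixed sink.
\item \emph{Incremental subgraph connectivity.} Vertices of a fixed undirected graph are switched on, and a query asks whether two active vertices are connected through active vertices.
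\item \emph{Incremental triangle detection.} Edges are inserted, and a query asks whether the graph has a triangle.
\end{enumerate}

\begin{corollary}[Linear sketches of the initial graph]\label{cor:graph}
Consider a data structure for one of these problems on graphs with at most $E$ edges and at most $E$ vertices. Suppose that it has linear preprocessing of size $E\tau$, expected query time $\tau$ and expected update time $\tau$. The update time may be amortized for (a) and (b). Then $\tau\ge E^{1/104-o(1)}$.
\end{corollary}
\begin{proof}
Take $m=\lceil n^{9/4}\rceil$, with $n$ as large as possible subject to $mn+n+1\le E$. Create a vertex $\alpha_q$ for each set, a vertex $\beta_j$ for each element, and one more vertex $\zeta$. Join $\alpha_q$ to $\beta_j$ when $A_{qj}=1$.

For (a), direct these edges towards the $\beta_j$. Inserting $j$ adds the arc $\beta_j\to\zeta$, and query $q$ asks whether $\alpha_q$ reaches $\zeta$. For (b), include all edges $\beta_j\zeta$ from the start, with only the $\beta_j$ switched off. Inserting $j$ switches on $\beta_j$, and query $q$ asks whether $\alpha_q$ is connected to $\zeta$. For (c), inserting $j$ adds the edge $\beta_j\zeta$. Query $q$ adds $\alpha_q\zeta$ and asks for a triangle.

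In each case the answer is yes exactly when $S_q\cap X\ne\emptyset$. The initial edge-indicator vector is an affine function of $A$, so the preprocessing is linear in $A$ and has size $O(mn\tau)$. Phase~II costs at most $n\tau$ expected probes, and Phase~III at most $2\tau$. Theorem~\ref{thm:main} gives $\tau\ge n^{1/32-o(1)}$, and $n=\Theta(E^{4/13})$.
\end{proof}

\begin{corollary}[Linear data structures for graph problems]\label{cor:graph-linear}
For all $C\ge1$ and $0<\eps<1$ there is $\delta>0$ such that the following holds for large $V$. Every linear data structure for (a) or (b) on $V$ vertices, with word size at most $C\log V$ and amortized update time at most $V^{1-\eps}$, has expected query time at least $V^\delta$.
\end{corollary}
\begin{proof}
Use the same graphs with $m=n=N=\lfloor(V-1)/2\rfloor$. Each insertion becomes one update and the query becomes one query, so we obtain a linear data structure for multiphase Disjointness. Apply Theorem~\ref{thm:linear} with $2C$ and $\eps/2$.
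\end{proof}

\end{document}
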